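\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\RS}{\mathbb{R}^{d\times d}_{\rm S}}
\newcommand{\RSb}{\mathbb{R}^{d\times d}_{{\rm S},>0,b}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\Wi}{{\rm Wi}}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\grad}{\nabla}
\newcommand{\I}{\boldsymbol{I}}
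\newcommand{\f}{\boldsymbol{f}}
\newcommand{\xx}{\boldsymbol{x}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\bV}{\boldsymbol{V}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bJ}{\boldsymbol{J}}
\newcommand{\bM}{\boldsymbol{M}}
\newcommand{\bzero}{\boldsymbol{0}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\str}{\boldsymbol{\tau}}
\newcommand{\strs}{\boldsymbol{\sigma}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\sst}{\strs_\star}
\newcommand{\sbar}{\overline{\strs}}
\newcommand{\tu}{\widetilde{\bu}}
\newcommand{\tS}{\widetilde{\bS}}

\begin{document}

\title{Finite-Time Blow-Up for the FENE-P Model}
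\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that strong solutions of the FENE-P system for a dilute polymeric fluid can become singular in finite time. The result holds in every smooth bounded domain $\D\subset\R^d$, $d=2$ or $3$, with no flow boundary conditions, and for all values of the physical parameters. The fluid may be unforced and initially at rest, with free energy arbitrarily close to the minimum. The initial conformation tensor is uniformly positive definite, its trace is bounded away from the extensibility parameter $b$, and it belongs to $W^{1,q}(\D)$ for some $q>d$. The trace then reaches $b$ at one point at a time $T$, while the stress and the velocity gradient grow exactly like $(T-t)^{-1/2}$. The total strain stays finite, so the Beale--Kato--Majda criterion fails in this class of solutions. Since a velocity gradient in $L^2(0,T;L^\infty(\D))$ excludes blow-up, the time exponent $2$ is optimal. We construct the solution by prescribing a singular conformation tensor at time $T$ and solving the stress equation backward, and the momentum equation forward, in time. The case of $C^\infty$ data is not settled here.
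\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

\subsection{The FENE-P model}

Let $\D\subset\R^d$, $d=2$ or $3$, be a bounded domain with smooth boundary, and let $\D_T:=(0,T)\times\D$. We write $\RS$ for the symmetric matrices, and $\RSb$ for those that are positive definite with trace less than $b$. In dimensionless variables, the FENE-P description of a dilute polymer solution filling $\D$ is the following problem.

\smallskip\noindent
{\bf (P)} Find a velocity $\bu$, a pressure $p$ and a conformation tensor $\strs$, with values in $\R^d$, $\R$ and $\RSb$, such that
\begin{subequations}\label{P}
\begin{alignat}{2}
\Re\,\big(\partial_t\bu+(\bu\cdot\grad)\bu\big)
&=-\grad p+(1-\e)\Delta\bu+\frac{\e}{\Wi}\div\big(A(\strs)\,\strs\big)+\f
\qquad&&\mbox{on }\D_T,\label{Pa}\\
\div\bu&=0&&\mbox{on }\D_T,\label{Pb}\\
\partial_t\strs+(\bu\cdot\grad)\strs
&=(\grad\bu)\strs+\strs(\grad\bu)^{\top}-\frac{A(\strs)\,\strs}{\Wi}
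&&\mbox{on }\D_T,\label{Pc}\\
\bu&=\bzero&&\mbox{on }(0,T)\times\partial\D,\label{Pd}\\
\bu(0,\cdot)&=\bu^0&&\mbox{on }\D,\label{Pe}\\
\strs(0,\cdot)&=\strs^0&&\mbox{on }\D;\label{Pf}
\end{alignat}
\end{subequations}
where $[\grad\bu]_{ij}=\partial u_i/\partial x_j$ and
\begin{equation}\label{Adef}
y(\bphi):=1-\frac{\tr(\bphi)}{b},\qquad A(\bphi):=\frac{\I}{y(\bphi)}-\bphi^{-1}.
\end{equation}
The parameters are the Reynolds number $\Re>0$, the Weissenberg number $\Wi>0$, the polymer viscosity fraction $\e\in(0,1)$ and the extensibility $b>0$. The body force $\f$ is given.

The purpose of the factor $1/y$ is to keep the polymer chains short of their maximal extension. Taking the trace of (\ref{Pc}) shows that the gap $y=y(\strs)$ satisfies
\begin{equation}\label{gap}
\partial_t y+(\bu\cdot\grad)y=-\frac2b\,\grad\bu:\strs+\frac1\Wi\Big(\frac1y-1-\frac db\Big).
\end{equation}
In a given flow with bounded velocity gradient, the spring term $1/y$ keeps the gap away from zero and the stress stays bounded. This is the main reason for preferring FENE-P to the Oldroyd-B model, its formal limit as $b\to\infty$. In {\bf (P)}, however, the velocity gradient is generated by the stress. This paper asks whether the spring still keeps the gap open in the coupled problem.

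Much is known at the level of the free energy
\begin{equation}\label{Fdef}
F(\bv,\bphi):=\frac{\Re}{2}\int_\D|\bv|^2\dd\xx-\frac{\e}{2\Wi}\int_\D\big[\,b\ln y(\bphi)+\ln\det(\bphi)+d\,\big]\dd\xx,
\end{equation}
which is dissipated when $\f=\bzero$, see Hu and Leli\`evre \cite{HL}. Global weak solutions of {\bf (P)} are due to Masmoudi \cite{M11}. Barrett and Boyaval \cite{BB} designed finite element schemes that inherit the free energy bound. They also treated the problem {\bf (P$_\alpha$)}, in which a stress diffusion term $\alpha\Delta\strs$ is added to the right-hand side of (\ref{Pc}) together with a homogeneous Neumann condition, and for $\alpha>0$ they proved convergence to weak solutions on convex polygons. These weak solutions satisfy $\tr(\strs)<b$ almost everywhere, but the free energy gives no positive lower bound on the gap.

For regular solutions without stress diffusion, the results available for large data are local or conditional. Local strong solutions of models of Oldroyd type were constructed by Guillop\'e and Saut \cite{GuS}, and, with stress in $W^{1,q}(\D)$, $q>d$, by Fern\'andez-Cara, Guill\'en and Ortega \cite{FGO}. Constantin and Sun \cite{CS} treated H\"older continuous stresses. For Oldroyd-B there are continuation criteria in the spirit of Beale, Kato and Majda \cite{BKM}, which require a bound that is $L^1$ in time; see Chemin and Masmoudi \cite{CM} and Lei, Masmoudi and Zhou \cite{LMZ}. For FENE-P, Peng \cite{Peng} recently obtained continuation of periodic $H^m$ solutions under the stronger condition $\grad\bu\in L^2(0,T;B^0_{\infty,1})$, the square being used to keep the gap open. The question of global regularity in two dimensions was raised in \cite{M13} for the kinetic FENE model, of which {\bf (P)} is the Peterlin closure. We know of no earlier result that decides whether the gap in {\bf (P)} can close.

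We prove that it can. For $d=2$ and $3$, and for all $\Re$, $\Wi$, $\e$ and $b$, Theorem \ref{main} provides $q>d$ and $\strs^0\in W^{1,q}(\D)$, with values in a compact subset of $\RSb$, for which the unique strong solution of {\bf (P)} satisfies
\begin{equation}\label{rates0}
b-\max_{\overline\D}\tr(\strs(t))\asymp(T-t)^{\frac12},\qquad
\|A(\strs(t))\,\strs(t)\|_{L^\infty}\asymp\|\grad\bu(t)\|_{L^\infty}\asymp(T-t)^{-\frac12}
\end{equation}
as $t$ approaches a finite time $T$. Here $\asymp$ denotes bounds from above and below. The initial velocity and the force can be prescribed, and may both vanish. The rate in (\ref{rates0}) is integrable in time, so the flow map stays bi-Lipschitz up to time $T$. Moreover, $\strs$ stays uniformly positive definite and bounded in $W^{1,q}(\D)$. The breakdown is therefore caused by finite extensibility itself. A singularity with finite total strain cannot occur for Oldroyd-B, whose stress equation is linear in $\strs$.

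The mechanism is as follows. Suppose that near the origin $y=r^\theta\Phi(\be)$, in polar coordinates $\xx=r\be$, with $\theta>0$ small. For a suitable angular profile $\Phi$, each dyadic shell induces inside itself a straining flow that stretches the polymers, at a rate comparable to the value of $1/y$ on the shell. About $1/\theta$ shells contribute comparably, so the stretching term in (\ref{gap}) is of order $1/(\theta y)$. For small $\theta$ it exceeds the spring term, whatever the physical parameters. Backward in time the gap then opens like $((T-t)/\theta)^{1/2}$, and the singular state is reached from a regular one.

Several ideas used here come from work on other equations. The approximation of a singular integral near a point by the contribution of the outer shells goes back to Kiselev and \v Sver\'ak \cite{KS}. Its combination with a small H\"older exponent, which produces the factor $1/\theta$, is the basis of Elgindi's singularity for the Euler equations \cite{E}. Solutions are built backward from the singular time in, for example, Merle \cite{Merle} and C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. The difficulty specific to {\bf (P)} is that the spring and the viscous response both damp variations of $y$ at a rate of order $y^{-2}\sim\theta/(T-t)$. Backward in time this is a growth rate that is not integrable. We absorb it by letting the H\"older exponent drop from $\theta$ at time $T$ to $\theta/2$ at earlier times.

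The paper is organized as follows. The remainder of this section fixes the notation and quotes the linear theory that we need. In Section \ref{sec2} we define strong solutions, show that $\grad\bu\in L^2(0,T;L^\infty)$ prevents their breakdown, and prove uniqueness. In Section \ref{sec3} we choose the singular state and formulate a terminal value problem {\bf (P$^\theta$)}. Section \ref{sec4} contains the main bounds, for a linearization of {\bf (P$^\theta$)}. In Section \ref{sec5} we solve {\bf (P$^\theta$)} by the Schauder fixed point theorem and deduce the blow-up result, Theorem \ref{main}. Corollary \ref{cor} draws the consequence for weak solutions of {\bf (P)} and {\bf (P$_\alpha$)}.

\subsection{Notation and auxiliary results}

We write $\bphi:\bpsi=\tr(\bphi^\top\bpsi)$ and use $|\cdot|$ for the Euclidean norms of vectors and matrices. The ball of radius $r$ about the origin is $\mathcal B_r$. Function spaces are over $\D$ unless stated otherwise, and we do not indicate their range. We set ${\rm V}:=\{\bv\in H^1_0:\div\bv=0\}$ and $\nu:=1-\e$. For $\bH\in\R^{d\times d}$ and $\bphi\in\RS$ with $y(\bphi)>0$, let
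\begin{equation}\label{BR}
B(\bphi):=\frac{\bphi}{y(\bphi)},\qquad R(\bH,\bphi):=\bH\bphi+\bphi\bH^\top-\frac{B(\bphi)-\I}{\Wi}.
\end{equation}
Then $A(\strs)\,\strs=B(\strs)-\I$, and the right-hand side of (\ref{Pc}) is $R(\grad\bu,\strs)$. Throughout we assume that
\begin{equation}\label{data}
\bu^0\in{\rm V}\cap W^{2,6},\qquad \f\in L^\infty(0,\infty;L^6).
\end{equation}

We use three standard facts about the Stokes system, valid for $s\in(1,\infty)$. First, if $\bv_{\partial}$ has zero flux through $\partial\D$, then the problem $-\nu\Delta\bv+\grad p=\bh$, $\div\bv=0$ in $\D$, $\bv=\bv_{\partial}$ on $\partial\D$, determines $\bv$ uniquely, and
\begin{equation}\label{S1}
\|\bv\|_{W^{j,s}}\le C\big(\|\bh\|_{W^{j-2,s}}+\|\bv_{\partial}\|_{W^{j-1/s,s}(\partial\D)}\big),\qquad j=1,2;
\end{equation}
see \cite[Section IV.6]{Galdi}. Second, let $\mathbb P$ be the Helmholtz projection and $\cA:=-\frac{\nu}{\Re}\mathbb P\Delta$ the Stokes operator in $\mathbb PL^s$. Then $-\cA$ generates an analytic semigroup, and the domain of $\cA^{1/2}$ consists of the divergence free fields in $W^{1,s}_0$, see Giga \cite{G81,G85}. Hence
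\begin{equation}\label{S2}
\|{\rm e}^{-t\cA}\bv\|_{W^{j,s}}\le C\,t^{-\frac{j-i}2}\|\bv\|_{W^{i,s}}\qquad\forall\bv\in{\rm Dom}(\cA^{i/2}),\quad t\in(0,1],
\end{equation}
for integers $0\le i\le j\le2$. Third, for $l\in(1,\infty)$ the solution of $\partial_t\bv+\cA\bv=\mathbb P\bh$ with $\bv(0)\in{\rm Dom}(\cA)$ satisfies
\begin{equation}\label{S3}
\|\partial_t\bv\|_{L^l(0,T;L^s)}+\|\bv\|_{L^l(0,T;W^{2,s})}\le C\big(\|\bv(0)\|_{W^{2,s}}+\|\bh\|_{L^l(0,T;L^s)}\big),
\end{equation}
uniformly for bounded $T$, see Giga and Sohr \cite{GiS}.

To measure oscillation at distance $r$ from the origin, let $\mathcal R_r:=\{\bz:r/2<|\bz|<2r\}$. For a function $\bphi$ on an open set $\Omega$, weakly differentiable away from the origin, we set
\[
[\bphi]_r:=r^{1-\frac d6}\,\|\grad\bphi\|_{L^6(\mathcal R_r\cap\Omega)}.
\]
The H\"older and Morrey inequalities give, with $C$ independent of $r$,
\begin{subequations}
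\begin{alignat}{2}
\|\grad\bphi\|_{L^s(\mathcal R_r\cap\Omega)}&\le C\,r^{\frac ds-1}[\bphi]_r\qquad&&\forall s\in[1,6],\label{Hol}\\
|\bphi(\bz)-\bphi(\bz')|&\le C\,\big(|\bz-\bz'|/r\big)^{1-\frac d6}[\bphi]_r\qquad&&\forall\bz,\bz'\in\mathcal R_r,\ \mbox{ if }\mathcal R_r\subset\Omega.\label{Mor}
\end{alignat}
\end{subequations}

\section{Strong solutions of the problem {\bf (P)}}
\label{sec2}

Let $q\in(d,6]$. We call $(\bu,\strs)$ a {\it strong solution of {\bf (P)} on $[0,T]$} if
\begin{equation}\label{strong}
\bu\in L^2(0,T;{\rm V}\cap W^{2,q})\cap H^1(0,T;L^q),\qquad
\strs\in L^\infty(0,T;W^{1,q})\cap H^1(0,T;L^q),
\end{equation}
the values of $\strs$ lie in a compact subset of $\RSb$, and (\ref{Pa}--f) hold almost everywhere for some $p$. A strong solution on $[0,T)$ is one that is strong on $[0,T']$ for all $T'<T$. This is the type of class used in \cite{FGO}. In it, $\strs$ and $\grad\bu$ are H\"older continuous in space, and (\ref{Pc}) holds along every particle path.

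\subsection{A continuation criterion}

The next result is a version, for the class (\ref{strong}), of the criterion in \cite{Peng}. We include it because Theorem \ref{main} will show that it is sharp.

\begin{proposition}\label{propcont}
Let $(\bu,\strs)$ be a strong solution of {\bf (P)} on $[0,T)$ with $\grad\bu\in L^2(0,T;L^\infty)$. Then it is a strong solution on $[0,T]$.
\end{proposition}

\begin{proof}
As $|\strs|\le b$, it follows from (\ref{gap}), Young's inequality and (\ref{Pb},c) that along particle paths
\[
\frac{\rm d}{{\rm d}t}\ln y\ge\frac1{\Wi\,y^2}-\frac{C(1+\|\grad\bu\|_{L^\infty})}{y}\ge-C\big(1+\|\grad\bu\|_{L^\infty}^2\big),
\qquad
\frac{\rm d}{{\rm d}t}\ln\det(\strs)\ge-\frac{d}{\Wi\,y}.
\]
So $\strs$ stays in a compact subset of $\RSb$. Let $N(t):=\int_0^t(\|\bu\|_{W^{2,q}}^2+\|\partial_t\bu\|_{L^q}^2)\dd t'$. The flow map is uniformly bi-Lipschitz. Differentiating the Lagrangian form of (\ref{Pc}) in space and applying Gronwall's inequality gives $\|\strs(t)\|_{W^{1,q}}^2\le C(1+N(t))$. Clearly also $\|\bu(t)\|^2_{L^q}\le C(1+N(t))$. Hence (\ref{S3}) yields
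\[
N(t)\le C+C\int_0^t\big(1+\|\grad\bu\|_{L^\infty}^2\big)(1+N)\dd t',
\]
and $N$ is bounded on $[0,T)$.
\end{proof}

\subsection{Uniqueness}

For $d=2$ we compare strong solutions also with weak solutions of {\bf (P$_\alpha$)}, $\alpha\ge0$, where {\bf (P$_0$)} is {\bf (P)}. By a weak solution we mean $\bu\in L^\infty(0,T;L^2)\cap L^2(0,T;{\rm V})$ and $\strs\in\RSb$ a.e., with $A(\strs)\,\strs\in L^2(\D_T)$, and $\grad\strs\in L^2(\D_T)$ if $\alpha>0$, that satisfy the equations and initial conditions in the weak sense. The test functions for the stress equation are smooth up to $\partial\D$.

\begin{proposition}\label{propuniq}
Let $(\bu,\strs)$ be a strong solution of {\bf (P)} on $[0,T]$. Then it is the only strong solution with its data. Moreover, let $d=2$, $\delta>0$, and let $(\bu',\strs')$ be a weak solution of {\bf (P$_\alpha$)}, $\alpha\ge0$, with the same data and $y(\strs')\ge\delta$ a.e.\ in $\D_T$. Then, with $C$ independent of $\alpha$,
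\begin{equation}\label{stab}
\|\bu'-\bu\|^2_{L^\infty(0,T;L^2)}+\|\strs'-\strs\|^2_{L^\infty(0,T;L^2)}\le C\alpha .
\end{equation}
\end{proposition}

\begin{proof}
We treat a second strong solution as a case of $\alpha=0$. Let $\bv:=\bu'-\bu$ and $\bphi:=\strs'-\strs$. On reducing $\delta$, we may assume that $y(\strs)\ge\delta$. The function $B$ is Lipschitz on the convex set $\RSb\cap\{y\ge\delta\}$. In both cases $\bv$ is an admissible test function for the difference of the momentum equations, so that
\[
\frac\Re2\frac{\rm d}{{\rm d}t}\|\bv\|_{L^2}^2+\nu\|\grad\bv\|_{L^2}^2\le\Re\,\|\grad\bu\|_{L^\infty}\|\bv\|^2_{L^2}+C\|\bphi\|_{L^2}\|\grad\bv\|_{L^2}.
\]
Next, $\partial_t\bphi+(\bu'\cdot\grad)\bphi-\alpha\Delta\strs'=\bpsi:=R(\grad\bu',\strs')-R(\grad\bu,\strs)-(\bv\cdot\grad)\strs$. As $H^1\hookrightarrow L^{2q/(q-2)}$, we have
\[
\|\bpsi\|_{L^2}\le C\|\grad\bv\|_{L^2}+C(1+\|\grad\bu\|_{L^\infty})\|\bphi\|_{L^2}.
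\]
We test with $\bphi$, which for $\alpha=0$ is justified by the renormalization theorem of DiPerna and Lions \cite{DL} for bounded solutions and velocities in $L^2(0,T;{\rm V})$. Since $\grad\strs'\cdot\grad\bphi\ge-\frac14|\grad\strs|^2$, we obtain
\[
\frac12\frac{\rm d}{{\rm d}t}\|\bphi\|_{L^2}^2\le\|\bpsi\|_{L^2}\|\bphi\|_{L^2}+\frac\alpha4\|\grad\strs\|_{L^2}^2 .
\]
Adding the two differential inequalities and applying the Young and Gronwall inequalities gives (\ref{stab}).
\end{proof}

\section{A terminal value problem {\bf (P$^\theta$)}}
\label{sec3}

\subsection{The strain induced by a stress}

Let $\bphi\in L^s(\R^d;\RS)$, $s\in(1,\infty)$, have compact support. Let $\bU$ be the solution of
\begin{equation}\label{whole}
-\nu\Delta\bU+\grad p=\frac\e\Wi\div\bphi,\qquad\div\bU=0\qquad\mbox{on }\R^d
\end{equation}
given by the Stokes fundamental solution. The map $\cT:\bphi\mapsto\grad\bU$ is a Fourier multiplier. Its symbol at frequencies of direction $\be\in\Sph$ is
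\[
\bphi\mapsto-\frac{\e}{\nu\,\Wi}\,(\I-\be\be^\top)\,\bphi\,\be\be^\top ,
\]
which is smooth, even and homogeneous of degree zero. By \cite[Chapter III, Theorem 6]{Stein},
\begin{equation}\label{Trep}
\cT\bphi(\bz)=K_0\,\bphi(\bz)+{\rm p.v.}\int_{\R^d}K(\bz-\bz')\,\bphi(\bz')\dd\bz' .
\end{equation}
Here $K_0$ and $K(\bz)$ are linear maps from $\RS$ to $\R^{d\times d}$. The kernel $K$ is smooth away from the origin, even, homogeneous of degree $-d$, and has mean zero on $\Sph$. The operator $\cT$ is bounded on $L^s(\R^d)$.

We fix a positive definite $\sst\in\RS$ that is not a multiple of $\I$ and has $\tr(\sst)=b$.

\begin{lemma}\label{lemk}
The function $k(\be):=\sst:K(\be)\sst$ has mean zero on $\Sph$ and does not vanish identically.
\end{lemma}

\begin{proof}
The first claim is inherited from $K$. If $k\equiv0$, then by (\ref{Trep}) the scalar operator $\eta\mapsto\sst:\cT(\eta\sst)$ has a constant symbol. This symbol is $-\frac{\e}{\nu\Wi}\big(|\sst\be|^2-(\be\cdot\sst\be)^2\big)$. It vanishes exactly when $\be$ is an eigenvector of $\sst$, so it is not constant.
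\end{proof}

We can therefore define an angular profile that is smaller where $k$ is larger:
\begin{equation}\label{Phi}
\Phi(\be):=\tfrac12-\kappa\,k(\be)\in[\tfrac14,\tfrac34],\qquad\kappa:=\big(4\max_{\Sph}|k|\big)^{-1}.
\end{equation}

\subsection{The problem (P$^\theta$)}

We place the origin at an arbitrary point of $\D$. We fix $r_0\in(0,\frac13]$ with $\mathcal B_{3r_0}\subset\D$, a function $\chi\in C_0^\infty(\mathcal B_{2r_0};[0,1])$ with $\chi=1$ on $\mathcal B_{r_0}$, and a Lipschitz background state $\sbar:\overline\D\to\RSb$. For $\theta\in(0,\frac1{20}]$ we set
\begin{equation}\label{stheta}
\strs_\theta(\ba):=\chi(\ba)\Big(1-|\ba|^\theta\,\Phi\Big(\frac{\ba}{|\ba|}\Big)\Big)\sst+(1-\chi(\ba))\,\sbar(\ba),\qquad y_\theta:=y(\strs_\theta).
\end{equation}
Thus $\strs_\theta(\bzero)=\sst$, and $y_\theta(r\be)=r^\theta\Phi(\be)$ for $r\le r_0$. We shall solve the following problem for small $\theta$ and $T$.

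\smallskip\noindent
{\bf (P$^\theta$)} Find $(\bu,p,\strs)$ that satisfies (\ref{Pa}--e), with $\strs\in C([0,T]\times\overline\D)$ and $\strs(T,\cdot)=\strs_\theta$, such that $\strs(t,\xx)\in\RSb$ for all $t<T$ and all $\xx\in\overline\D$.

\smallskip
The construction uses three further parameters, $\Lambda\ge2$, $\lambda\in(0,1]$ and $L\ge1$. The order in which the parameters will be chosen is
\[
\Lambda,\quad\lambda,\quad L,\quad\theta,\quad T.
\]
From here on we distinguish three kinds of generic positive constants.
\begin{itemize}
\item $c_0$ and $C_0$ depend only on $\D$, $\Re$, $\Wi$, $\e$, $b$, $\bu^0$, $\f$, $\sst$, $\sbar$, $r_0$ and $\chi$.
\item $C$ may depend also on $\Lambda$ and $\lambda$, but not on $L$, $\theta$ or $T$.
\item $C_\theta$ may depend also on $\Lambda$, $\lambda$, $L$ and $\theta$, but not on $T$.
\end{itemize}
``For $T$ small'' means below a threshold of the last kind. It follows from (\ref{Phi}) and (\ref{stheta}) that on $\overline\D$
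\begin{equation}\label{sbd}
c_0\I\le\strs_\theta\le C_0\I,\qquad c_0|\ba|^\theta\le y_\theta\le C_0|\ba|^\theta,\qquad|\strs_\theta-\sst|+|\ba|\,|\grad\strs_\theta|\le C_0|\ba|^\theta .
\end{equation}

\subsection{Weights and a singular integral bound}

We introduce
\begin{equation}\label{weights}
\begin{gathered}
\rho(r):=r^\theta,\qquad w(t):=\Big(\frac{T-t}{\theta}\Big)^{\frac12},\qquad m(t,r):=\big(\rho\,(\rho+w)\big)^{\frac12},\\
\mu(t,r):=\frac{m}{(\rho+w)^2},\qquad g(t,r):=\frac1{\theta(\rho+w)}+t^{-\frac13},
\end{gathered}
\end{equation}
and assume that $T\le\theta$, so that $w\le1$. At distance $r$ from the singular particle, the gap will be comparable to $\rho+w$. The weights $m$ and $\mu$ will bound the oscillations of $\strs$ and $B(\strs)$, and $g$ will bound $|\grad\bu|$. The term $t^{-1/3}$ allows for an initial layer in the velocity. In pointwise bounds at $\ba$ or $\bz$, the weights are evaluated at $r=|\ba|$ or $r=|\bz|$.

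We have $\rho\le m$ and $\mu\le(\rho+w)^{-1}$. Logarithmic differentiation shows that
\begin{equation}\label{slow}
\omega(r')\le\max\{r/r',r'/r\}^\theta\,\omega(r)\qquad\mbox{for }\omega\in\{\rho,\ \rho+w,\ m,\ \mu,\ g\}.
\end{equation}
As ${\rm d}r/r={\rm d}\rho/(\theta\rho)$ and ${\rm d}t=-2\theta w\,{\rm d}w$, we also have for $t<T$
\begin{subequations}
\begin{gather}
\int_r^\infty\mu\,\frac{{\rm d}r'}{r'}=\frac{2}{\theta w}\Big[1-\Big(\frac{\rho}{\rho+w}\Big)^{\frac12}\Big]\le\frac2{\theta(\rho+w)},\qquad
\int_0^1(\rho+w)\,\mu\,\frac{{\rm d}r}{r}\le\frac{2}{\theta w^{1/2}},\label{intr}\\
\int_t^T\mu\dd t'\le4\theta m,\qquad\int_t^T\frac{{\rm d}t'}{w}=2\theta w,\qquad\int_t^T(t')^{-\frac13}\dd t'\le w^{\frac43},\qquad\int_t^Tg\dd t'\le3w.\label{intt}
\end{gather}
\end{subequations}
From now on
\begin{equation}\label{qdef}
q:=\frac{4d}{4-\theta}\in(d,6).
\end{equation}
Since $\frac dq-1+\frac\theta2=\frac\theta4>0$, summing (\ref{Hol}) over dyadic $r$ gives
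\begin{equation}\label{W1q}
\|\grad\bphi\|_{L^q}\le C_\theta\sup_{r>0}\,r^{-\frac\theta2}[\bphi]_r
\end{equation}
for bounded functions $\bphi$ on $\D$. The origin is removable here because $d\ge2$.

The next lemma is a weighted form of the expansions in \cite{KS,E}. Its constants do not depend on $\theta$.

\begin{lemma}\label{lemCZ}
Let $t<T$, and let $\bphi:\R^d\to\RS$ be supported in $\mathcal B_1$, with $|\bphi(\bz)|\le(\rho+w)^{-1}$ for all $\bz$ and $[\bphi]_r\le\mu$ for all $r>0$. Then for all $r>0$ and $\bz\ne\bzero$
\begin{equation}\label{CZ}
[\cT\bphi]_r\le C_0\,\mu,\qquad\Big|\cT\bphi(\bz)-\int_{|\bz'|>2|\bz|}K(\bz')\,\bphi(\bz')\dd\bz'\Big|\le\frac{C_0}{\rho+w}.
\end{equation}
\end{lemma}

\begin{proof}
As in (\ref{W1q}), $\bphi\in W^{1,q}(\R^d)$, so $\grad\cT\bphi=\cT\grad\bphi$. We split $\grad\bphi$ into its restriction to $\{r/8<|\bz'|<8r\}$ and the rest. By the $L^6$ boundedness of $\cT$ and (\ref{slow}), the first part contributes at most $C_0\mu(t,r)$ to $[\cT\bphi]_r$. By (\ref{Hol}) with $s=1$ and (\ref{slow}), the image of the rest is bounded pointwise on $\mathcal R_r$ by
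\[
\frac{C_0}{r}\sum_{j\ge2}\Big[2^{-j(d-1)}\mu(t,2^{-j}r)+2^{-j}\mu(t,2^jr)\Big]\le\frac{C_0\,\mu(t,r)}{r}.
\]
This proves the first bound.

Now let $r=|\bz|$. As $K$ is even and has mean zero, the difference in the second bound equals
\begin{align*}
&K_0\bphi(\bz)+\int_{|\bz-\bz'|<r/2}K(\bz-\bz')\big(\bphi(\bz')-\bphi(\bz)\big)\dd\bz'\\
&\quad+\int_{|\bz-\bz'|>r/2,\ |\bz'|<2r}K(\bz-\bz')\bphi(\bz')\dd\bz'+\int_{|\bz'|>2r}\big(K(\bz'-\bz)-K(\bz')\big)\bphi(\bz')\dd\bz'.
\end{align*}
The second term is at most $C_0\mu$ by (\ref{Mor}). The kernels in the last two terms are bounded by $C_0r^{-d}$ and $C_0r|\bz'|^{-d-1}$, respectively. By (\ref{slow}), all four terms are thus bounded by $C_0(\rho+w)^{-1}$.
\end{proof}

\section{Bounds for a linearization of {\bf (P$^\theta$)}}
\label{sec4}

\subsection{The linearized problem}

We label each particle by its position $\ba$ at time $T$. Our unknowns are the Eulerian velocity $\bu(t,\xx)$ and the Lagrangian conformation tensor $\bS(t,\ba)$. Let $\cK$ be the set of pairs $(\bu,\bS)\in C([0,T]\times\overline\D;\R^d\times\RS)$ such that, with $Y:=y(\bS)$, we have for all $0<t<t_1\le T$, $\ba\in\overline\D$ and $r>0$
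\begin{subequations}
\begin{gather}
\bu(t)\in{\rm V},\qquad\|\grad\bu(t)\|_{L^6}\le L,\qquad\|\grad\bu(t)\|_{L^\infty}\le L\,g(t,0),\label{K1}\\
\bS(T,\ba)=\strs_\theta(\ba),\qquad|\bS(t_1,\ba)-\bS(t,\ba)|\le L\int_t^{t_1}g(t',|\ba|)\dd t',\label{K2}\\
[\bS(t)-\strs_\theta]_r\le\theta^{\frac12}\,m(t,r),\label{K3}\\
|Y(t,\ba)-y_\theta(\ba)|\le\tfrac12\,y_\theta(\ba)\quad\mbox{if }\ |\ba|^\theta\ge\Lambda\,w(t),\label{K4}\\
Y(t,\ba)\ge\lambda\,w(t).\label{K5}
\end{gather}
\end{subequations}
The set $\cK$ is bounded, and it is convex because $y$ is affine. It is closed under uniform convergence by the lower semicontinuity of the norms.

Let $(\bu,\bS)\in\cK$. By (\ref{K1}) and (\ref{intt}), the Lipschitz constant of $\bu$, extended by zero, is integrable on $(0,T)$. Hence
\[
\partial_t\bX(t,\ba)=\bu(t,\bX(t,\ba)),\qquad\bX(T,\ba)=\ba
\]
defines measure preserving bi-Lipschitz maps $\bX(t,\cdot)$ of $\overline\D$ onto itself. We define $\bxi$, $\strs$ and $\str$ by
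\begin{equation}\label{euler}
\bxi(t):=\bX(t,\bzero),\qquad\strs(t,\bX(t,\ba)):=\bS(t,\ba),\qquad\str:=B(\strs).
\end{equation}
For a function $\bphi$ of $(t,\xx)$ we write $\bphi^{\bxi}(t,\bz):=\bphi(t,\bxi(t)+\bz)$. All bounds in this section are uniform over $\cK$.

\begin{lemma}\label{lembasic}
For $T$ small, every $(\bu,\bS)\in\cK$ satisfies
\begin{subequations}
\begin{gather}
|\bX(t,\ba)-\bX(t,\ba')-(\ba-\ba')|\le\theta\,|\ba-\ba'|,\qquad|\bX(t,\ba)-\ba|\le C_0LT\le\frac{r_0}4,\label{Xbd}\\
c_0\I\le\bS\le C_0\I,\qquad|\bS-\sst|\le C_\theta(\rho+w),\qquad[\bS]_r\le C_0\,m,\label{Sbd}\\
Y\ge C^{-1}(\rho+w),\qquad|B(\bS)|\le\frac{C}{\rho+w},\qquad[B(\bS)]_r\le C\mu.\label{Bbd}
\end{gather}
\end{subequations}
The bounds {\rm(\ref{Sbd},c)} hold also with $\strs^{\bxi}$ in place of $\bS$.
\end{lemma}

\begin{proof}
Gronwall's inequality gives the first bound in (\ref{Xbd}) with ${\rm e}^{3Lw}-1$ in place of $\theta$, and the second follows from $\|\bu\|_{L^\infty}\le C_0L$. By (\ref{K2}) and (\ref{intt}), $|\bS-\strs_\theta|\le3Lw$. Together with (\ref{sbd}) and (\ref{K3}), this gives (\ref{Sbd}). The bound on $Y$ follows from (\ref{K4}) and (\ref{sbd}) if $\rho\ge\Lambda w$, and from (\ref{K5}) otherwise. The other two bounds in (\ref{Bbd}) follow from it, since the derivative of $B$ at $\bS$ is bounded by $C_0Y^{-2}$.

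By (\ref{Xbd}), the map $\ba\mapsto\bX(t,\ba)-\bxi(t)$ fixes the origin, and both it and its inverse have Lipschitz constant at most $2$. So for any $\bphi$
\begin{equation}\label{transfer}
[\bphi^{\bxi}]_r\le C_0\sum_{j=-1}^1[\bphi\circ\bX]_{2^jr}\qquad\mbox{and}\qquad[\bphi\circ\bX]_r\le C_0\sum_{j=-1}^1[\bphi^{\bxi}]_{2^jr}.
\end{equation}
The last claim now follows from (\ref{slow}).
\end{proof}

In particular, $|\str^{\bxi}|\le C|\bz|^{-\theta}$, so $\|\str(t)\|_{L^6}\le C$. We consider the following linear problem.

\smallskip\noindent
{\bf (P$^\theta_{\rm lin}$)} Given $(\bu,\bS)\in\cK$, let $\tu\in L^\infty(0,T;L^2)\cap L^2(0,T;{\rm V})$ be the unique weak solution of
\begin{subequations}
\begin{equation}\label{lina}
\Re\,\partial_t\tu-\nu\Delta\tu+\grad\widetilde p=\frac\e\Wi\div\str+\f-\Re\,(\bu\cdot\grad)\bu,\qquad\tu(0)=\bu^0.
\end{equation}
With $\bH(t,\ba):=(\grad\tu)(t,\bX(t,\ba))$, set
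\begin{equation}\label{linb}
\tS(t,\ba):=\strs_\theta(\ba)-\int_t^TR\big(\bH(t',\ba),\bS(t',\ba)\big)\dd t'.
\end{equation}
\end{subequations}
We write $\cF(\bu,\bS):=(\tu,\tS)$. Our aim is to show that $\cF$ maps $\cK$ into itself.

\subsection{Bounds on the velocity}

The strain induced at $\bxi(t)$ by the shell of radius $r$, and by all shells beyond it, is given by
\begin{equation}\label{JM}
\bJ(t,r):=\int_{\Sph}K(\be)\,(\chi\str)^{\bxi}(t,r\be)\dd\be,\qquad\bM(t,r):=\int_r^\infty\bJ(t,r')\frac{{\rm d}r'}{r'}.
\end{equation}
The function $(\chi\str)^{\bxi}$ is supported in $\mathcal B_1$, and $\grad\chi^{\bxi}$ vanishes on $\mathcal B_{r_0/2}$. Hence Lemma \ref{lembasic} gives
\begin{equation}\label{chitau}
|(\chi\str)^{\bxi}|\le\frac C{\rho+w},\qquad[(\chi\str)^{\bxi}]_r\le C\mu,\qquad\|(1-\chi)\str\|_{W^{1,6}}\le C .
\end{equation}
As $K$ has mean zero, we deduce from (\ref{Mor}) and (\ref{intr}) that
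\begin{equation}\label{JMbd}
|\bJ|\le C\mu,\qquad|\bM|\le\frac{C}{\theta(\rho+w)}.
\end{equation}
In particular $\bM(t,\cdot)$ is continuous on $[0,\infty)$ for $t<T$. The next lemma shows that $\bM$ is the only part of the velocity gradient that carries the factor $1/\theta$. Inertia and the boundary contribute terms of lower order.

\begin{lemma}\label{lemvel}
For $T$ small, there is a function $n\ge0$ with $\int_0^Tn\dd t\le\theta$ such that, for a.a.\ $t\in(0,T)$, all $\ba\in\overline\D$ and all $r>0$,
\begin{subequations}
\begin{gather}
\|\grad\tu(t)\|_{L^6}\le C,\qquad\|\partial_t\tu\|_{L^{3/2}(0,T;L^6)}\le C_\theta,\label{ubd}\\
[\bH(t)]_r\le C\mu+\rho\,n(t),\label{Hosc}\\
|\bH(t,\ba)-\bM(t,2|\ba|)|\le\frac{C}{\rho+w}+t^{-\frac13}.\label{HM}
\end{gather}
\end{subequations}
\end{lemma}

\begin{proof}
{\it Step 1: the stationary part.} Let $\bU(t)\in{\rm V}$ solve $-\nu\Delta\bU+\grad p=\frac\e\Wi\div\str(t)$ on $\D$. By (\ref{S1}), $\|\bU(t)\|_{W^{1,6}}\le C$ for $t\in[0,T)$. We write $\bU=\bU_1+\bU_2$, where $\bU_1$ solves (\ref{whole}) with $\bphi=\chi\str$. Near $\partial\D$, each derivative of $\bU_1$ is bounded by a multiple of $\|\str\|_{L^1}$. The field $\bU_2$ solves the Stokes problem with force $\frac\e\Wi\div((1-\chi)\str)$ and boundary values $-\bU_1$. So (\ref{S1}) and (\ref{chitau}) give
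\begin{equation}\label{U2}
\grad\bU=\cT(\chi\str)+\grad\bU_2,\qquad\|\bU_2(t)\|_{W^{2,6}}\le C.
\end{equation}

{\it Step 2: its time derivative.} Let $s:=6d/(d+6)$, so that $s\in(1,2]$, $\frac ds-1=\frac d6$ and $W^{1,s}\hookrightarrow L^6$. As $\bX$ preserves measure, we have in the sense of distributions
\[
\partial_t\str=\big(\partial_tB(\bS)\big)\circ\bX^{-1}-(\bu\cdot\grad)\str .
\]
By (\ref{K2}) and (\ref{Bbd}), $|\partial_tB(\bS)|\le C_0Lg\,Y^{-2}\le C_\theta|\ba|^{-3\theta}t^{-1/3}$, and $|\ba|^{-3\theta}\in L^s$. Since $\mu\le r^{-\theta}$ and $\frac d6-\theta\ge\frac14$, summing (\ref{Hol}) over dyadic $r$ gives $\|\grad\str\|_{L^s}\le C$. Hence (\ref{S1}) yields
\begin{equation}\label{Ut}
\|\partial_t\bU\|_{L^6}\le C_0\|\partial_t\bU\|_{W^{1,s}}\le C_0\|\partial_t\str\|_{L^s}\le C_\theta\,t^{-\frac13}.
\end{equation}
This bound does not degenerate as $t\to T$.

{\it Step 3: the inertial correction.} The field $\bV:=\tu-\bU$ is given by
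\[
\bV(t)={\rm e}^{-t\cA}\big(\bu^0-\bU(0)\big)+\int_0^t{\rm e}^{-(t-t')\cA}\,\mathbb P\bh(t')\dd t',\qquad\bh:=\frac\f\Re-(\bu\cdot\grad)\bu-\partial_t\bU .
\]
By (\ref{data}), (\ref{K1}) and (\ref{Ut}), $\|\bh(t)\|_{L^6}\le C_\theta t^{-1/3}$. We use (\ref{S2}) and the interpolation inequality $\|\grad\bv\|_{L^\infty}^2\le C_0\|\bv\|_{W^{1,6}}\|\bv\|_{W^{2,6}}$ to obtain
\begin{align*}
\|\bV(t)\|_{W^{1,6}}&\le C+C_\theta\int_0^t(t-t')^{-\frac12}(t')^{-\frac13}\dd t'\le C+C_\theta\,t^{\frac16},\\
\|\grad\bV(t)\|_{L^\infty}&\le C\,t^{-\frac14}+C_\theta\int_0^t(t-t')^{-\frac34}(t')^{-\frac13}\dd t'\le C_\theta\,t^{-\frac14}.
\end{align*}
The first term of $\bV$ has $W^{2,6}$ norm at most $Ct^{-1/2}$. Applying (\ref{S3}) to the second, we get
\[
\|\bV\|_{L^{3/2}(0,T;W^{2,6})}+\|\partial_t\bV\|_{L^{3/2}(0,T;L^6)}\le C_\theta .
\]
This proves (\ref{ubd}) for $T$ small.

{\it Step 4: conclusion.} We have $\grad\tu=\cT(\chi\str)+\grad\bv$ with $\bv:=\bU_2+\bV$. For $T$ small,
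\[
\|\grad\bv(t)\|_{L^\infty}\le C_\theta\,t^{-\frac14}\le t^{-\frac13},\qquad\int_0^T\|\bv\|_{W^{2,6}}\dd t\le C_\theta\,T^{\frac13}.
\]
As $\D$ is bounded and $\theta\le1-\frac d6$, we also have $[(\grad\bv)^{\bxi}]_r\le C_0\,\rho\,\|\bv\|_{W^{2,6}}$. By (\ref{chitau}), Lemma \ref{lemCZ} applies to $C^{-1}(\chi\str)^{\bxi}$. Its first bound and (\ref{transfer}) give (\ref{Hosc}) with $n:=C_0\|\bv\|_{W^{2,6}}$. Its second bound gives (\ref{HM}) for $\ba\ne\bzero$, but with $\bM(t,2|\bz|)$, $\bz=\bX(t,\ba)-\bxi(t)$, in place of $\bM(t,2|\ba|)$. These two differ by at most $C\mu$, by (\ref{Xbd}) and (\ref{JMbd}). Finally, (\ref{Hosc}) and (\ref{W1q}) imply that
\begin{equation}\label{W2q}
\|\tu(t)\|_{W^{2,q}}\le C_\theta\big(w(t)^{-\frac32}+n(t)\big).
\end{equation}
So $\bH(t,\cdot)$ is continuous, and (\ref{HM}) holds also at $\ba=\bzero$.
\end{proof}

\subsection{A lower bound on the stretching}

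We now show that, up to small errors, every shell stretches the polymers inside it. The leading terms below have constants that do not depend on $\Lambda$ or $\lambda$, which is what will allow us to choose these two parameters.

\begin{lemma}\label{lemJ}
Let $T$ be small, $t\in(0,T)$ and $E_t:=\{r>0:(r/2)^\theta\ge\Lambda w(t)\}$. Then
\begin{subequations}
\begin{alignat}{2}
|\bJ(t,r)|&\le\frac{C_0}{\rho}&&\forall r\in E_t,\label{Jup}\\
\sst:\bJ(t,r)&\ge\frac{c_0}{\rho}\,{\bf 1}_{E_t}(r)-C\theta^{\frac12}\mu-C_\theta(\rho+w)\mu\qquad&&\forall r\in(0,1).\label{Jlow}
\end{alignat}
\end{subequations}
\end{lemma}

\begin{proof}
If $\bxi(t)+r\be\in\D$, let $\ba(\be)$ be its label, and write $\bS_{\be}:=\bS(t,\ba(\be))$ and $Y_{\be}:=y(\bS_{\be})$. By (\ref{Xbd}), $|\ba(\be)-r\be|\le2\theta r$, so $\ba(\be)\in\mathcal R_r$. It follows from (\ref{K4}) and (\ref{sbd}) that
\begin{equation}\label{Yout}
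c_0\,\rho\le Y_{\be}\le C_0\,\rho\qquad\mbox{if }r\in E_t.
\end{equation}
As $|\bS|\le C_0$, this proves (\ref{Jup}).

For $r\in(r_0/2,1)$ we have $|\bJ|+\rho^{-1}\le C$ and $(\rho+w)\mu\ge c_0$, so (\ref{Jlow}) holds if $C_\theta$ is large enough. Let $r\le r_0/2$. Then $\chi^{\bxi}(t,r\be)=1$, and
\begin{equation}\label{Jsplit}
\sst:\bJ(t,r)=\int_{\Sph}\frac{k(\be)}{Y_{\be}}\dd\be+\int_{\Sph}\sst:K(\be)\frac{\bS_{\be}-\sst}{Y_{\be}}\dd\be=:I_1+I_2 .
\end{equation}
By (\ref{Mor}) and (\ref{Sbd},c), the oscillation of $(\bS_{\be}-\sst)/Y_{\be}$ over $\Sph$ is at most $C_\theta\,m/(\rho+w)$. As $K$ has mean zero, $|I_2|\le C_\theta(\rho+w)\mu$.

To bound $I_1$, we note from (\ref{sbd}) that $|y_\theta(\ba(\be))-\rho\,\Phi(\be)|\le C_0\theta\rho$. By (\ref{K3}) and (\ref{Mor}), the oscillation of $Y-y_\theta$ over $\mathcal R_r$ is at most $C_0\theta^{1/2}m$. Choose $\be_0$ with $k(\be_0)=0$. Recalling (\ref{Phi}), we obtain
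\[
\big|Y_{\be_0}-Y_{\be}-\kappa\,\rho\,k(\be)\big|\le C_0\,\theta^{\frac12}m\qquad\forall\be\in\Sph.
\]
Since $k$ has mean zero, it follows with (\ref{Bbd}) that
\[
I_1=\int_{\Sph}k(\be)\,\frac{Y_{\be_0}-Y_{\be}}{Y_{\be}\,Y_{\be_0}}\dd\be\ge\kappa\,\rho\int_{\Sph}\frac{k(\be)^2}{Y_{\be}\,Y_{\be_0}}\dd\be-C\theta^{\frac12}\mu .
\]
The first term on the right is nonnegative. If $r\in E_t$, it is at least $c_0/\rho$ by (\ref{Yout}) and Lemma \ref{lemk}.
\end{proof}

\subsection{Bounds on the conformation tensor}

\begin{proposition}\label{propinv}
There exist $\Lambda$, $\lambda$, $L$ and $\theta$ such that, for $T$ small, $\cK$ is not empty and $\cF(\cK)\subset\cK$.
\end{proposition}

\begin{proof}
We derive the bounds for arbitrary parameters, and choose the parameters in the last step. Let $\widetilde Y:=y(\tS)$.

{\it Step 1: upper bounds.} By (\ref{HM}), (\ref{JMbd}), (\ref{BR}) and Lemma \ref{lembasic},
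\begin{equation}\label{Rbd}
|\bH|\le Cg,\qquad|\partial_t\tS|=|R(\bH,\bS)|\le C_0|\bH|+\frac{C}{\rho+w}\le Cg .
\end{equation}
The product rule and (\ref{Hosc}) then give $[R(\bH,\bS)]_r\le C(\mu+\rho\,n+g\,m)$. We integrate over $(t,T)$, using (\ref{intt}) and the fact that $m$ decreases in time. This yields
\begin{equation}\label{new3}
[\tS(t)-\strs_\theta]_r\le C\,(\theta+w(t))\,m(t,r).
\end{equation}
By (\ref{ubd}), (\ref{Rbd}), (\ref{new3}) and (\ref{W1q}), both $\tu$ and $\tS$ are continuous on $[0,T]\times\overline\D$.

{\it Step 2: the gap in the outer region.} Let $\rho=|\ba|^\theta\ge\Lambda w(t)$ and $t'\in[t,T)$. Then $[2|\ba|,\infty)\subset E_{t'}$, so (\ref{Jup}) gives $|\bM(t',2|\ba|)|\le C_0/(\theta\rho)$. By (\ref{HM}) and (\ref{Rbd}),
\[
|\partial_t\tS(t',\ba)|\le\frac{C_0+C\theta}{\theta\rho}+C_0\,(t')^{-\frac13}.
\]
As $T-t=\theta w(t)^2$, it follows from (\ref{intt}) and (\ref{sbd}) that
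\begin{equation}\label{new4}
|\widetilde Y(t,\ba)-y_\theta(\ba)|\le(C_0+C\theta)\Big(\frac{w(t)^2}{\rho}+w(t)\Big)\le\frac{C_0+C\theta}{\Lambda}\,y_\theta(\ba).
\end{equation}

{\it Step 3: the gap in the inner region.} Let $|\ba|^\theta<\Lambda w(t)$ and $t'\in[t,T)$, and let $T$ be so small that $4\Lambda w(0)\le1$. Every $r$ with $2\Lambda w(t)\le r^\theta<1$ belongs to $E_{t'}$ and exceeds $2|\ba|$. The integral of $\rho^{-1}\,{\rm d}r/r$ over these $r$ is
\[
\frac1\theta\Big(\frac1{2\Lambda w(t)}-1\Big)\ge\frac{1}{4\theta\Lambda w(t)}.
\]
We integrate (\ref{Jlow}), at time $t'$, over $r\in(2|\ba|,1)$ against ${\rm d}r/r$. On noting (\ref{intr}) and (\ref{HM}), we obtain
\begin{equation}\label{Hlow}
\sst:\bH(t',\ba)\ge\frac{c_0}{\theta\Lambda\,w(t)}-\frac{C}{\theta^{1/2}\,w(t')}-\frac{C_\theta}{w(t')^{1/2}}-C_0\,(t')^{-\frac13}.
\end{equation}
By (\ref{Sbd}), $|\bS(t',\ba)-\sst|\le C_\theta w(t)$. Hence (\ref{BR}), (\ref{Bbd}) and (\ref{Rbd}) give at $(t',\ba)$
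\[
\tr\big(R(\bH,\bS)\big)=2\,\bH:\bS-\frac{\tr(B(\bS))-d}{\Wi}\ge2\,\sst:\bH-C_\theta\,w(t)\,g(t',0)-\frac{C}{w(t')}.
\]
By (\ref{linb}), $\widetilde Y(t,\ba)=y_\theta(\ba)+b^{-1}\int_t^T\tr(R(\bH,\bS))\dd t'$, and $y_\theta\ge0$. Using (\ref{intt}) and $\int_t^Tw^{-1/2}\dd t'=\frac43\theta\,w(t)^{3/2}$, we conclude that
\begin{equation}\label{new5}
\widetilde Y(t,\ba)\ge\Big(\frac{c_0}{\Lambda}-C\theta^{\frac12}-C_\theta\,w(t)^{\frac13}\Big)w(t).
\end{equation}

{\it Step 4: choice of the parameters.} First we fix $\Lambda\ge2$ with $C_0/\Lambda\le\frac14$, where $C_0$ is the constant on the right of (\ref{new4}). Next we fix $\lambda\in(0,1]$ such that $\lambda\le c_0/(2\Lambda)$, with $c_0$ from (\ref{new5}), and such that $y_\theta\ge\lambda|\ba|^\theta$ for all $\theta$, see (\ref{sbd}). All constants of type $C$ are now determined. We take $L\ge\max\{1,b\}$ larger than those in (\ref{ubd}) and (\ref{Rbd}), so that $(\tu,\tS)$ satisfies (\ref{K1},b). These bounds extend from a.a.\ $t$ to all $t$ by lower semicontinuity.

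We now take $\theta$ small, and then $T$ small. Then (\ref{new3}) implies (\ref{K3}), (\ref{new4}) implies (\ref{K4}), and (\ref{new5}) implies (\ref{K5}) in the inner region. In the outer region, $\widetilde Y\ge\frac12y_\theta\ge\frac12\lambda\Lambda w\ge\lambda w$. Hence $\cF(\cK)\subset\cK$.

Finally, $\cK$ contains the pair
\[
\bu=\bzero,\qquad\bS=\strs_\theta-\frac{\lambda\,w^2}{\rho+w}\,\sst,\qquad\mbox{for which}\quad Y=y_\theta+\frac{\lambda\,w^2}{\rho+w}.
\]
Indeed, $|\partial_t\bS|\le b/(\theta(\rho+w))$ and $[\bS-\strs_\theta]_r\le C_0\theta\rho$, which give (\ref{K2},c) for small $\theta$. If $\rho\ge\Lambda w$, then $0\le Y-y_\theta\le\frac14\lambda\rho\le\frac14y_\theta$. Everywhere, $Y\ge\lambda\rho+\lambda(w-\rho)=\lambda w$.
\end{proof}

\section{Finite-time blow-up for {\bf (P)}}
\label{sec5}

\subsection{Existence of a solution to (P$^\theta$)}

We fix $\Lambda$, $\lambda$, $L$ and $\theta$ as in the proof of Proposition \ref{propinv}. On reducing $\theta$, we may assume that the constants in (\ref{Hlow}) satisfy
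\begin{equation}\label{thetasmall}
C\theta^{\frac12}\le\frac{c_0}{2\Lambda}.
\end{equation}

\begin{proposition}\label{propex}
For $T$ small, $\cF$ has a fixed point $(\bu,\bS)\in\cK$. With $\strs$ defined by {\rm(\ref{euler})}, the pair $(\bu,\strs)$ solves {\bf (P$^\theta$)}. It is a strong solution of {\bf (P)} on $[0,T)$ with $\strs^0:=\strs(0,\cdot)$ and $q$ given by {\rm(\ref{qdef})}.
\end{proposition}

\begin{proof}
By (\ref{ubd}), the fields $\tu$ are bounded in $L^\infty(0,T;W^{1,6})\cap C^{0,1/3}([0,T];L^6)$. By (\ref{K2}), (\ref{Sbd}) and (\ref{W1q}), the fields $\tS$ are equicontinuous in time and bounded in $L^\infty(0,T;W^{1,q})$. So $\cF(\cK)$ is relatively compact in $C([0,T]\times\overline\D)$.

To prove that $\cF$ is continuous, let $(\bu_j,\bS_j)\to(\bu,\bS)$ uniformly in $\cK$, and let $T'<T$. By (\ref{K1}), Gronwall's inequality and (\ref{Xbd}), the flows $\bX_j$ and their inverses converge uniformly. By (\ref{K5}), $\str_j\to\str$ uniformly on $[0,T']\times\overline\D$. Since $(\bu_j\cdot\grad)\bu_j=\div(\bu_j\bu_j^\top)$, every limit point of $\{\tu_j\}$ solves (\ref{lina}). Therefore $\tu_j\to\tu$ uniformly.

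By (\ref{W2q}), $\{\tu_j\}$ is bounded in $L^1(0,T';W^{2,q})$. Interpolation gives $\grad\tu_j\to\grad\tu$, and hence $\bH_j\to\bH$, in $L^1(0,T';C(\overline\D))$. So the part of the integral (\ref{linb}) over $t'<T'$ converges uniformly. By (\ref{K2}), the remaining part is at most $3Lw(T')$ for all $j$. Letting $T'\to T$, we see that $\tS_j\to\tS$ uniformly.

The Schauder theorem now provides a fixed point. For it, (\ref{lina}) is (\ref{Pa}), and (\ref{linb}) is the Lagrangian form of (\ref{Pc}) with $\strs(T,\cdot)=\strs_\theta$. By (\ref{Sbd}) and (\ref{K5}), the values of $\strs$ on $[0,T']\times\overline\D$ lie in a compact subset of $\RSb$. By (\ref{Xbd},b) and (\ref{W1q}), $\strs\in L^\infty(0,T;W^{1,q})$ and $\strs^0\in W^{1,q}$. The right-hand side of (\ref{lina}) thus belongs to $L^\infty(0,T';L^q)$, and (\ref{S3}) gives the regularity of $\bu$ required in (\ref{strong}). That of $\partial_t\strs$ follows from (\ref{Pc}).
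\end{proof}

\subsection{Blow-up}

\begin{theorem}\label{main}
Let $\D\subset\R^d$, $d=2$ or $3$, be a smooth bounded domain, let $\Re,\Wi,b>0$ and $\e\in(0,1)$, and let $\bu^0$ and $\f$ satisfy {\rm(\ref{data})}. Let $\xx_\star\in\D$ and $\eta>0$, and let $\sbar:\overline\D\to\RSb$ be Lipschitz. Then there exist $q>d$, $T_0>0$ and $C_\star\ge1$ with the following property. For each $T\in(0,T_0]$ there is an initial datum $\strs^0\in W^{1,q}(\D)$, with values in a compact subset of $\RSb$ and
\begin{equation}\label{close}
|F(\bu^0,\strs^0)-F(\bu^0,\sbar)|\le\eta,\qquad|\strs^0(\xx)-\sbar(\xx)|\le\eta\quad\mbox{if }|\xx-\xx_\star|\ge\eta,
\end{equation}
for which {\bf (P)} has a unique strong solution $(\bu,\strs)$ on $[0,T)$, and this solution blows up at time $T$. More precisely:

\smallskip\noindent
{\rm(i)} For a.a.\ $t\in(T/2,T)$,
\begin{subequations}
\begin{alignat}{2}
C_\star^{-1}(T-t)^{\frac12}&\le b-\max_{\overline\D}\tr(\strs(t))&&\le C_\star(T-t)^{\frac12},\label{ratea}\\
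C_\star^{-1}(T-t)^{-\frac12}&\le\|A(\strs(t))\,\strs(t)\|_{L^\infty}&&\le C_\star(T-t)^{-\frac12},\label{rateb}\\
C_\star^{-1}(T-t)^{-\frac12}&\le\|\grad\bu(t)\|_{L^\infty}&&\le C_\star(T-t)^{-\frac12}.\label{ratec}
\end{alignat}
\end{subequations}

\noindent
{\rm(ii)} As $t\to T$, $\strs(t,\cdot)$ converges uniformly to a field whose trace equals $b$ at $\xx_\star$ and is less than $b$ elsewhere.

\smallskip\noindent
{\rm(iii)} We have $\strs\ge C_\star^{-1}\I$ on $\D_T$, and
\[
\strs\in L^\infty(0,T;W^{1,q}),\qquad\bu\in L^\infty(0,T;W^{1,6}),\qquad\grad\bu\in L^l(0,T;L^\infty)\quad\forall l\in[1,2).
\]
\end{theorem}

\begin{proof}
We take $\xx_\star$ as the origin, and first choose $r_0\le\eta/2$. Outside $\mathcal B_{2r_0}$ we have $\strs_\theta=\sbar$. Inside, (\ref{stheta}) shows that $\min\{\frac14|\ba|,\min_{\overline\D}y(\sbar)\}\le y_\theta\le1$, and that the eigenvalues of $\strs_\theta$ lie in a compact subinterval of $(0,\infty)$ independent of $r_0$ and $\theta$. So for $r_0$ small enough, $|F(\bu^0,\strs_\theta)-F(\bu^0,\sbar)|\le\eta/2$ for all $\theta$.

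With this $r_0$, let $(\bu,\strs)$ be given by Proposition \ref{propex}. It is the only strong solution with its data, by Proposition \ref{propuniq}. As $T\to0$, both $\bS(0,\cdot)$ and $\strs^0$ converge uniformly to $\strs_\theta$, by (\ref{K2}) and (\ref{Xbd}). Since $\bX(0,\cdot)$ preserves measure, (\ref{Sbd},c) and dominated convergence give $F(\bu^0,\strs^0)=F(\bu^0,\bS(0,\cdot))\to F(\bu^0,\strs_\theta)$. This proves (\ref{close}) for $T$ small.

By (\ref{K5}), (\ref{K2}) and $y_\theta(\bzero)=0$, we have
\[
\lambda\,w(t)\le\min_{\overline\D}y(\strs(t))\le Y(t,\bzero)\le C_0L\,w(t),
\]
which is (\ref{ratea}). As $A(\strs)\,\strs=\strs/y(\strs)-\I$ and $c_0\I\le\strs\le C_0\I$, we obtain (\ref{rateb}) for $T$ small. If $t>T/2$, then $t^{-1/3}\le(T-t)^{-1/3}$, so the upper bound in (\ref{ratec}) follows from (\ref{K1}). For the lower bound we take $\ba=\bzero$ and $t'=t$ in (\ref{Hlow}). By (\ref{thetasmall}), for $T$ small,
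\[
\sst:\grad\bu(t,\bxi(t))\ge\frac{c_0}{2\theta\Lambda\,w(t)}-C_\theta\,w(t)^{-\frac23}\ge\frac{c_0}{4\theta\Lambda\,w(t)}.
\]

Statement (ii) holds because $\strs$ is continuous on $[0,T]\times\overline\D$ and $\strs(T,\cdot)=\strs_\theta$. Statement (iii) follows from (\ref{Xbd},b), (\ref{W1q}) and (\ref{K1}).
\end{proof}

In particular, one may take $\f=\bzero$, $\bu^0=\bzero$ and the equilibrium $\sbar=\frac{b}{b+d}\I$, which minimizes $F$. The flow is then driven only by the relaxation of an arbitrarily small excess of free energy. Statements (i) and (iii) also show that in Proposition \ref{propcont} the space $L^2(0,T;L^\infty)$ cannot be replaced by $L^l(0,T;L^\infty)$ for any $l<2$, or even by the weak space $L^{2,\infty}(0,T;L^\infty)$.

In two dimensions, the singularity is not avoided by passing to weak solutions, and a small stress diffusion does not restore a uniform gap.

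\begin{corollary}\label{cor}
Let $d=2$, and let $T$ and the data be as in Theorem \ref{main}. Then every weak solution $(\bu',\strs')$ of {\bf (P)} satisfies $\|\tr(\strs')\|_{L^\infty(\D_T)}=b$, and so has unbounded stress. Moreover, any family $\{(\bu_\alpha,\strs_\alpha)\}_{\alpha>0}$ of weak solutions of {\bf (P$_\alpha$)} satisfies
\[
\lim_{\alpha\to0_+}\|\tr(\strs_\alpha)\|_{L^\infty(\D_T)}=b .
\]
\end{corollary}

\begin{proof}
Otherwise there is a $\delta>0$ such that $y(\strs')\ge\delta$, or $y(\strs_\alpha)\ge\delta$ along a sequence $\alpha\to0_+$, a.e.\ in $\D_T$. Applying (\ref{stab}) on $[0,T']$ for each $T'<T$, we find that the strong solution satisfies $y(\strs)\ge\delta$ on $\D_T$. This contradicts (\ref{ratea}).
\end{proof}

\begin{remark}
Inertia plays no part in the singularity. For creeping flow, that is $\Re=0$ with {\rm(\ref{Pe})} dropped, and $\f=\bzero$, one has $\tu=\bU$ and $\bV=\bzero$ in the proof of Lemma \ref{lemvel}. The rest of the construction is unchanged, with {\rm(\ref{S1})} in place of {\rm(\ref{S3})}, and gives a solution that satisfies {\rm(i)--(iii)}.
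\end{remark}

\begin{remark}
The exponent $q$ that we obtain is close to $d$, so $\strs^0$ is H\"older continuous only with a small exponent. Also, $\tr(\strs^0)$ comes within $O(T^{1/2})$ of $b$ near $\xx_\star$. The smallness of $\theta$ is used in an essential way, in {\rm(\ref{new3})} and {\rm(\ref{new5})}. We do not know whether the gap can close from $C^\infty$ data, or for a fixed $\alpha>0$, and we make no claim that the singularity is stable.
\end{remark}

\end{document}
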